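\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Stat}{Statement}
\newtheorem{cor}{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\bq}{\bar q}
\newenvironment{Proof}{\noindent{\it Proof.\,}}{\hfill$\Box$\medskip}

\title{Local-global convergence in the Buckley--Osthus\\ and sublinear preferential attachment models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Laws of large numbers are known for degrees, second degrees and other local counts in preferential attachment graphs. They do not cover parameters defined by optimization, since the local limit does not determine these parameters.

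We prove that the Buckley--Osthus graph converges almost surely in the local-global sense, for every initial attractiveness and every number of edges per vertex. The same holds for every nondecreasing sublinear attachment rule. Consequently the independence ratio, the domination ratio, the maximum cut and minimum bisection per vertex, the modularity, and the free energy of every finite spin system with positive weights have deterministic limits. The proof replaces the interpolation method, whose convexity assumption is not available here, by a comparison with planted graphs.
\end{abstract}

\section{Introduction}

The web graph and many other networks have heavy-tailed degrees, which the classical random graph models do not produce. Barab\'asi and Albert \cite{BA} explained this by preferential attachment, and Bollob\'as and Riordan \cite{BR} turned their description into a precise model. The Buckley--Osthus graph $H^n_{a,m}$ \cite{BO} has an additional parameter $a>0$, the initial attractiveness, and degree exponent $2+a$. The case $a=1$ is the Bollob\'as--Riordan graph. Sublinear attachment rules go back to Krapivsky, Redner and Leyvraz \cite{KRL}.

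We treat these models together. Fix $m\in\mathbb N$ and a nondecreasing function $f:\{0,1,\dots\}\to(0,\infty)$. Vertices $1,2,\dots$ arrive in turn, and each sends $m$ edges, one after another. The edges of vertex $1$ are loops. An edge sent by $v>1$ goes to $u<v$ with probability proportional to $f(j)$, where $j$ is the current in-degree of $u$. It becomes a loop with probability proportional to a weight $g\ge0$, which may depend on the position $i\le m$ of the edge and on the number of loops already at $v$. Let $G_n$ be the graph on the first $n$ vertices. We assume throughout that
$$
f(j)=j+ma\ \text{ for some }a>0,\qquad\text{or}\qquad f(j)=o(j).
$$
In the first case, with $g=ia+(\text{number of loops at }v)$, the graph $G_n$ is exactly $H^n_{a,m}$. The second case includes uniform attachment and $f(j)=(j+1)^\alpha$, $0<\alpha<1$.

The local structure of such graphs is well studied. A typical result concerns the second degree of a vertex, which is roughly the size of its second neighborhood.

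\begin{Th}{\rm (Kupavskii, Ostroumova, Shabanov and Tetali, \cite{KOST})}
Let $\delta>0$ and $k=O(n^{1/(2+a+\delta)})$. The number of vertices of $H^n_{a,1}$ with second degree at least $k$ has expectation $\Theta(n/k^a)$, and its ratio to this expectation tends to $1$ in probability.
\end{Th}

Berger, Borgs, Chayes and Saberi \cite{BBCS} found the local limit of linear preferential attachment graphs. It gives the frequency of every fixed neighborhood, and also the matching ratio \cite{BT}. But many questions about a network are not local. Two disjoint copies of a graph have the same neighborhood frequencies as the graph itself and have a bisection with no edges, whereas preferential attachment graphs with $m\ge2$ are expanders \cite{MPS}. Independent sets, dominating sets and communities are also found by global optimization. Bounds are available, see \cite{CKZ} for domination and \cite{PPR,RS,MRSS} for modularity. As far as we know, none of these parameters was known to have a limit for $m\ge2$.

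For Erd\H os--R\'enyi and regular graphs, limits of this kind were obtained by Bayati, Gamarnik and Tetali \cite{BGT} with the interpolation method, see also \cite{Sal,Hua}. That method needs a convexity property. In a growing graph outgoing half-edges are joined only to incoming ones, so the interaction is bipartite and the property is lost, even for independent sets. Non-convex free energies were recently identified in \cite{CIM,CHI}, but those results concern dense Gaussian interactions.

In this paper we prove that all these limits exist. They follow from one statement: $G_n$ converges almost surely in the local-global sense of Bollob\'as and Riordan \cite{BR2} and Hatami, Lov\'asz and Szegedy \cite{HLS}.

The proof first replaces $G_n$ by a random matching with finitely many vertex types. We then take good colorings along the best subsequence of sizes. After a few edge changes they look locally like a planted coloring. If the planted graph could be distinguished from the random one at other sizes, belief propagation would have a fixed point with too much entropy. We turn such a fixed point into a local coloring that is forbidden by the first moment method. So the planted graph is close to the random one at all large sizes, and it carries the good colorings to these sizes.

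Several ingredients come from earlier work. The entropy $\Sigma$ below is that of Bowen \cite{Bow} and Bordenave and Caputo \cite{BC}. Its use to decide which colorings occur on random graphs is due to Backhausz and Szegedy \cite{BS}, see also \cite{BBS}. Pinning and the cavity method for planted models are from \cite{Mon,CKPZ}, and a bound on planted entropy by local entropies, close in spirit to Lemma \ref{planted}, appears in \cite{FIID}. Our repair of edges is a local form of Marton's coupling \cite{Mar}. The monotonicity of the Bethe entropy is modeled on \cite{KYMP}. We prove endogeny of messages, in the sense of \cite{AB}, by a revealment argument like that of \cite{SS}.

Section \ref{sec2} contains the definitions and the statements. In Section \ref{sec3} we deduce the main results from an auxiliary theorem, which is proved in Section \ref{sec4}.

\section{Definitions and results}\label{sec2}

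\subsection{Definitions}

Graphs may have loops and multiple edges. Fix a finite set $S$ and a radius $r$. For a marking $\sigma:V(G)\to S$, let $N_r(G,\sigma)$ be the distribution of the marked ball of radius $r$ around a uniformly random vertex, up to isomorphism. Distances between distributions are taken in total variation. Put
$$
\cN_r^S(G)=\{N_r(G,\sigma):\sigma\in S^{V(G)}\}.
$$
A sequence of graphs converges {\it locally-globally} if these sets converge in the Hausdorff metric for all $r$ and $S$. For $|S|=1$ this condition is local convergence.

For a bounded Lipschitz function $\Phi$ on distributions of marked $r$-balls, the {\it free energy} is
$$
F(G)=\ln\sum_{\sigma\in S^{V(G)}}\exp\bigl(|V(G)|\,\Phi(N_r(G,\sigma))\bigr).
$$
We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and $h$ for the binary entropy function. The symbol $o_\delta(1)$ denotes a quantity that tends to zero in the indicated limit of $\delta$.

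\subsection{Convergence}

\begin{Th}\label{LG}
For all $r$ and $S$ there is a deterministic compact set $\cN_r^S$ such that $\cN_r^S(G_n)\to\cN_r^S$ almost surely in the Hausdorff metric.
\end{Th}

\begin{Th}\label{FE}
For all $r$, $S$ and $\Phi$ the ratio $F(G_n)/n$ converges almost surely to a constant. The constant depends on the model only through $f$ and $m$.
\end{Th}

\begin{cor}\label{cor1}
The independence number, the domination number, the maximum cut and the minimum bisection of $G_n$, divided by $n$, converge almost surely to constants. So does the modularity of $G_n$, and so does
$$
\frac1n\ln\sum_{\sigma}\prod_v\psi(\sigma_v)\prod_{uv\in E(G_n)}\psi'(\sigma_u,\sigma_v)
$$
for any positive $\psi$ on $S$ and positive symmetric $\psi'$ on $S^2$.
\end{cor}

The constant in Theorem \ref{FE} is given by \eqref{phi} and \eqref{limit} below. This formula involves several limits. We obtain neither a closed form nor a rate of convergence.

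\subsection{Graphs with finitely many types}\label{types}

A {\it type} is a finite ordered list of {\it ports} (half-edges), each with a sign $\pm$ and a label. A {\it scheme} is a distribution $\rho$ on a finite set of types under which, for every label $\ell$, the expected numbers of positive and of negative ports with label $\ell$ are equal. We denote this number by $q(\ell)$ and put $\bq=\sum_\ell q(\ell)$. Given $n$ vertices with types for which these numbers agree exactly, a graph is a label-preserving matching of the positive ports to the negative ones. Let $Q$ be the uniform distribution on such graphs. We always assume that the frequencies of types tend to $\rho$.

A scheme $p$ {\it refines} $\rho$ if each of its types $\tau$ and labels $c$ lies over a type $t$ and a label $\ell$ of $\rho$, compatibly with the ports, and $\rho$ is the image of $p$. We call $\tau$ a vertex color and $c$ an edge color, and define $q(c)$ as above. A {\it coloring} of a graph gives each vertex a color over its type, so that matched ports have equal colors. Put
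$$
\Sigma(p)=H(\tau\mid t)-\bq\,H(c\mid\ell),
$$
where $\tau$ has law $p$ and $c$ has law $q/\bq$.

Fix integer color counts close to $np$. The {\it planted model} is a uniformly random pair $(G,\tau)$ consisting of a graph and a coloring with these counts. It converges locally in probability to the {\it Markov tree} of $p$. In this tree the root color has law $p$, and every port is joined to a vertex sampled independently from the size-biased law of the ports with the opposite sign and the same color.

A marking $\sigma$ defines a {\it level $k$ coloring} for each $k\ge1$. The color of $v$ is the tree of non-backtracking walks of length at most $k$ from $v$, with types, ports and marks. The color of an edge is the common part of the trees of its two ends. By induction on the depth, any matching that respects these colors gives every vertex the same tree again. A {\it process} $\cP$ is a random rooted marked tree whose level $k$ law $\cP_k$ is a scheme refining $\rho$ for every $k$. We write $\Sigma_k(\cP)=\Sigma(\cP_k)$, and $\Phi(\cP)$ for the value of $\Phi$ at the law of the $r$-ball.

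Fix a refinement $p$. A {\it channel} $W$ specifies, for each sign and each edge color $c$, the law of an observation of $c$. We think of it as information arriving from the end of the edge with that sign. We identify a channel with the laws of the resulting posterior distributions of $c$ given $\ell$, and use the weak topology on these laws. We write $W\preceq W'$ if $W$ can be simulated from $W'$ without knowing $c$. The channel $W_\theta$ is $W$ erased with probability $\theta$.

The {\it belief propagation} operator $T$ is defined as follows. Given a sign and a color, sample a vertex with a port of this sign and color, as in the Markov tree. The channel $TW$ outputs its type, the number of the port, and independent $W$-observations arriving at its other ports. The {\it Bethe entropy} is
$$
\cB(W)=H(\tau\mid t,Y_1,\dots,Y_d)-\bq\,H(c\mid\ell,Y^+,Y^-).
$$
Here $Y_1,\dots,Y_d$ arrive at the ports of a vertex, $Y^\pm$ arrive from the ends of an edge, and all observations are independent given the colors. Both $T$ and $\cB$ are continuous, and $T$ preserves $\preceq$. Put
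$$
b(p)=\sup\{\cB(W_\theta):\ 0<\theta<1,\ W=T(W_\theta)\}.
$$

The following auxiliary theorem treats graphs with finitely many types.

\begin{Th}\label{aux}
Under $Q$ the ratio $\E F(G)/n$ tends to
\begin{equation}\label{phi}
\varphi(\rho)=\lim_{\varepsilon\downarrow0}\ \sup\bigl\{\Phi(\cP)+\Sigma_k(\cP):\ k>r,\ b(\cP_k)\le\Sigma_k(\cP)+\varepsilon\bigr\},
\end{equation}
where $\cP$ ranges over processes with marks in $S$.
\end{Th}

Its proof rests on three lemmas. The {\it cost} of $p$ is the infimum of the numbers $\kappa$ with the following property. For all $R$ and $\delta>0$ there are infinitely many $n$ such that, with $Q$-probability at least $e^{-\kappa n}$, the graph has a marking by colors of $p$ whose $R$-balls (with their ports) are distributed within $\delta$ of those of the Markov tree.

\begin{Lem}\label{repair}
There is a process $\cP$ with marks in $S$ such that $\limsup\E F(G)/n\le\Phi(\cP)+\Sigma_k(\cP)$ for all $k$, and the cost of $\cP_k$ tends to $0$ as $k\to\infty$.
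\end{Lem}

\begin{Lem}\label{cert}
If the cost of $p$ is less than $\kappa$, then $b(p)\le\Sigma(p)+\kappa$.
\end{Lem}

\begin{Lem}\label{planted}
In the planted model of $p$ we have $\limsup H(\tau\mid G)/n\le b(p)$.
\end{Lem}

We prove Theorem \ref{FE} in Subsections \ref{ss31} and \ref{ss32}, and Theorem \ref{LG} and Corollary \ref{cor1} in Subsection \ref{ss33}. Theorem \ref{aux} is deduced from the lemmas in Subsection \ref{ss41}. The lemmas are proved in Subsections \ref{ss42}, \ref{ss43} and \ref{ss44}.

\section{Convergence}\label{sec3}

\subsection{Evolution of the degrees}\label{ss31}

Let $d_n(v)$ be the in-degree of $v$ in $G_n$, with $d_n(v)=0$ for $v>n$. Let $\zeta$ be the pure birth process with $\zeta(u)=0$ for $u\le0$ and rate $f(j)$ in state $j$. Put $\gamma(u)=\E f(\zeta(u))$.

\begin{Lem}\label{deg}
There is a unique $\lambda>0$ with $\int_0^\infty\gamma(u)e^{-\lambda u}du=m$. Almost surely, for all rational $x_1,\dots,x_k\in(0,1]$, the empirical distribution of
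$\bigl(v/n,\ (d_{\lfloor x_in\rfloor}(v))_{i\le k}\bigr)$, $v\le n$, tends to the distribution of
$$\bigl(y,\ (\zeta(\lambda^{-1}\ln(x_i/y)))_{i\le k}\bigr),$$
where $y$ is uniform on $(0,1)$ and independent of $\zeta$. The degree distributions of $G_n$ are almost surely uniformly integrable.
\end{Lem}

\begin{Proof}
Put $A(n)=\sum_{v\le n}f(d_n(v))$. This sequence is nondecreasing, and $f(0)n\le A(n)\le Cn$. Count the vertices that were born in a given interval, had given in-degrees at finitely many earlier times, and now have in-degree $j$. Take the interval and the times to be rational multiples of $n$, and call the count $N_j$. One edge changes $N_j$ by at most $1$. Apart from births and a negligible number of loops, the expected change is $f(j-1)N_{j-1}-f(j)N_j$ divided by the total weight. By Azuma's inequality and the Borel--Cantelli lemma, almost surely the martingale parts of all these counts are $o(n)$.

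On this event, take any subsequence along which $A(\lfloor xn\rfloor)/n\to s(x)$ at all continuity points $x>0$ of $s$. Put $\Lambda(x)=\int_1^x m\,dz/s(z)$. The limits of the normalized counts solve the forward equations of $\zeta$ in the time $\Lambda$. These equations are triangular and have a unique solution. So the asserted convergence holds along the subsequence with $\zeta(\Lambda(x_i)-\Lambda(y))$ as the limit. It remains to show that $s(x)=m\lambda x$.

If $f(j)=j+ma$, then $A(n)=(a+1)mn$ and $\gamma(u)=mae^u$, so we can take $\lambda=a+1$. If $f(j)=o(j)$, then the values $f(d_n(v))$ are uniformly integrable, because the mean in-degree is $m$. Hence $s(x)=\int_0^x\gamma(\Lambda(x)-\Lambda(y))\,dy$ almost everywhere. Substitute $u=\Lambda(x)$, which ranges over $\mathbb R$. The function $\beta(u)=dx/du=s(x)/m$ satisfies
$$
\beta(u)=\frac1m\int_0^\infty\gamma(w)\beta(u-w)\,dw .
$$
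By Deny's theorem \cite{Den}, a nonnegative locally integrable solution of such a convolution equation is almost everywhere a mixture of the exponentials $e^{\lambda u}$ with $\int_0^\infty\gamma(w)e^{-\lambda w}dw=m$. The integral decreases strictly in $\lambda$ where it is finite, and it is infinite for $\lambda\le0$. So there is exactly one such $\lambda$, and it is positive. Therefore $x=\beta/\lambda$ and $s(x)=m\lambda x$.

Finally, $\E\zeta(\lambda^{-1}\ln(1/y))=\int_0^\infty\gamma(u)e^{-\lambda u}du=m$. Thus the limiting in-degree has the same mean as the in-degree in $G_n$, which gives uniform integrability.
\end{Proof}

By uniform integrability, a set of at most $\varepsilon n$ vertices has total degree at most $o_\varepsilon(1)n$ for large $n$. Applying this $r$ times, we see that
\begin{equation}\label{UI}
\text{at most }o_\Delta(1)n\text{ vertices lie within distance }r\text{ of a vertex of degree greater than }\Delta .
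\end{equation}

\subsection{Interpretation of the model as a random matching}\label{ss32}

A {\it switching} exchanges the partners of two ports with the same sign and label. If all degrees are at most $\Delta$, a switching changes $n\Phi(N_r(G,\sigma))$, and hence $F$, by at most a constant $L=L(\Phi,r,\Delta)$. It is important that $L$ does not depend on the number of labels.

\begin{Stat}\label{conc}
Let $G$ have law $Q$ and $M$ edges.

{\rm(i)} We have $\ln\E e^{z(F-\E F)}\le z^2L^2M/2$ for all $z$, also conditionally on any partial matching.

{\rm(ii)} Conditioning on $k$ given edges changes $\E F$ by at most $Lk$.

{\rm(iii)} Adding, deleting or changing the types of $o(n)$ vertices changes $\E F$ by $o(n)$.
\end{Stat}

\begin{Proof}
At most one switching turns a uniform matching into a uniform matching that contains a given edge. This proves (ii). It also bounds by $L$ the differences of the martingale that exposes the edges one by one, which proves (i). For (iii), condition each of the two graphs on $o(n)$ edges so that the same ports remain in both, and match these ports in the same way.
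\end{Proof}

We now prove Theorem \ref{FE}. Fix $\Delta>m$ and $K\ge2$. Put $n_k=\lfloor kn/K\rfloor$ and call $(n_{k-1},n_k]$ the $k$th block. Label an edge by the block of the vertex that sent it. A vertex of block $k$ has $m$ positive ports with label $k$, and one negative port for each edge that it receives. Number its negative ports with equal labels at random. In this way $G_n$ becomes a matching. Call an edge {\it short} if both its ends lie in one block. Let $\cC_n$ consist of the types of all vertices and the short edges.

Given $\cC_n$, every matching of the remaining ports is possible, because a remaining negative port with label $k$ belongs to a block before $k$. The probability of such a matching is a product of attachment weights divided by a product of total weights. The first product is determined by $\cC_n$: a vertex receives its short edges first, and then its in-degree runs through consecutive values. The total weights in block $1$ are also determined by $\cC_n$. In block $k\ge2$ they lie between $A(n_{k-1})$ and $A(n_k)+C$, and these two numbers are determined by $\cC_n$. So for large $n$ the conditional law of the matching has density at most
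\begin{equation}\label{dens}
\prod_{k=2}^K\left(\frac{A(n_k)+C}{A(n_{k-1})}\right)^{m(n/K+1)}\le\exp\left(\frac{C'n\ln K}{K}\right)
\end{equation}
with respect to the uniform law.

Split every vertex of degree greater than $\Delta$ into vertices with one port each, and call the result $G_n^\circ$. It has finitely many types. By Lemma \ref{deg}, almost surely its type frequencies tend to a deterministic scheme $\rho_{\Delta,K}$, and its number of vertices is $(\alpha_\Delta+o(1))n$, where $\alpha_\Delta\to1$ as $\Delta\to\infty$. The number of short edges divided by $n$ tends to
$$\E\,\zeta\bigl(\lambda^{-1}\ln(\lceil Ky\rceil/Ky)\bigr),$$
which is $o_K(1)$ by dominated convergence.

By Theorem \ref{aux} and Statement \ref{conc}(ii), the mean of $F(G_n^\circ)/n$ under the uniform completion of $\cC_n$ is $\alpha_\Delta\varphi(\rho_{\Delta,K})+L\,o_K(1)+o(1)$. By \eqref{dens} and Statement \ref{conc}(i), the conditional probability that $F(G_n^\circ)/n$ deviates from this mean by $\varepsilon$ is at most
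$$
2\exp\left(\frac{C'n\ln K}K-\frac{\varepsilon^2n}{2mL^2}\right).
$$
For large $K$ this is summable in $n$. Hence, almost surely,
$$
\limsup_{n\to\infty}\bigl|F(G_n^\circ)/n-\alpha_\Delta\varphi(\rho_{\Delta,K})\bigr|=o_K(1).
$$
The graph $G_n^\circ$ does not depend on $K$, so $F(G_n^\circ)/n$ has a deterministic limit.

By \eqref{UI}, markings of $G_n$ and $G_n^\circ$ that agree on the unsplit vertices have $r$-ball distributions within $o_\Delta(1)$. The split vertices and their replacements can be marked in $\exp(o_\Delta(1)n)$ ways. So $|F(G_n)-F(G_n^\circ)|\le o_\Delta(1)n$ for large $n$, and almost surely
\begin{equation}\label{limit}
\lim_{n\to\infty}\frac{F(G_n)}n=\lim_{\Delta\to\infty}\lim_{K\to\infty}\varphi(\rho_{\Delta,K}).
\end{equation}
The schemes $\rho_{\Delta,K}$ depend only on $f$ and $m$. This proves Theorem \ref{FE}.

\subsection{Proof of Theorem \ref{LG} and Corollary \ref{cor1}}\label{ss33}

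The quantity $F(G_n)/n$ is within $\ln|S|$ of $\max_\sigma\Phi(N_r(G_n,\sigma))$. Applying Theorem \ref{FE} to $\beta\Phi$ and letting $\beta\to\infty$, we see that this maximum converges almost surely to a constant. In particular, this holds for the distance from a fixed distribution $\chi$ to $\cN_r^S(G_n)$. These distances are $1$-Lipschitz in $\chi$, and the space of distributions is separable. So almost surely they converge, uniformly on compact sets, to a deterministic function of $\chi$. By \eqref{UI}, the union of the sets $\cN_r^S(G_n)$ is relatively compact. Therefore these sets converge to the zero set of that function. Theorem \ref{LG} follows.

For the corollary we ignore loops in independent sets and take $S=\{0,1\}$. The independence ratio is the maximum over $\sigma$ of the fraction of vertices that have mark $1$ and no neighbor with mark $1$. The domination ratio is the minimum fraction of vertices that have mark $1$ or have no neighbor with mark $1$. Both are of the form just considered.

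For the other parameters, discard the edges that touch a vertex of degree greater than $\Delta$. There are $o_\Delta(1)n$ of them. The number of remaining edges with given marks at their ends, divided by $n$, is a Lipschitz function of $N_2(G_n,\sigma)$. This treats the maximum cut and the spin systems. For bisection, add a penalty of $\Delta$ times the difference of the sizes of the parts. For modularity, restricting to $k$ parts changes the optimum by at most $1/k$ \cite{DT}, and the score of a partition into $k$ parts is a Lipschitz function of the same edge frequencies. Letting $\Delta$ and $k$ tend to infinity completes the proof.

\section{Estimation of $\E F(G)$}\label{sec4}

In this section $\rho$ is fixed. Schemes with a given support form a relatively open rational polytope, so any refinement $p$ can be approximated by admissible integer counts $np+o(n)$. By Statement \ref{conc}(iii), we may pass to the type counts that such an approximation induces. We may also discard types of frequency zero.

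\begin{Stat}\label{count}
The $Q$-expected number of colorings with given counts $np+o(n)$ is $e^{n\Sigma(p)+o(n)}$. The expected number of colorings with frequencies within $\delta$ of $p$ is at most $e^{n(\Sigma(p)+o_\delta(1))}$ for large $n$.
\end{Stat}

\begin{Proof}
Let $n_t,n_\tau$ be the numbers of vertices and $M_\ell,M_c$ the numbers of edges of each kind. The first expectation equals
$$\frac{\prod_t n_t!}{\prod_\tau n_\tau!}\cdot\frac{\prod_cM_c!}{\prod_\ell M_\ell!}.$$
Apply Stirling's formula, and note that there are polynomially many count vectors.
\end{Proof}

A marking is determined by any of its level $k$ colorings. So Statement \ref{count} shows that $\Sigma_k(\cP)$ is nonincreasing in $k$.

\subsection{Proof of Theorem \ref{aux}}\label{ss41}

Lemmas \ref{repair} and \ref{cert} give $\limsup\E F/n\le\varphi(\rho)$.

Conversely, let $k>r$ and $b(\cP_k)\le\Sigma_k(\cP)+\varepsilon$. Consider the planted model of $\cP_k$, and let $P$ be the law of its graph. The pair $(G,\tau)$ is uniform, so Statement \ref{count} gives
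$$
H(\tau\mid G)=n\Sigma_k(\cP)+\KL(P\|Q)+o(n).
$$
By Lemma \ref{planted}, $\KL(P\|Q)\le\varepsilon n+o(n)$. Let $\sigma$ be the marking that underlies $\tau$. Given $G$, each of $\sigma$ and $\tau$ determines the other, and $\Phi(N_r(G,\sigma))\to\Phi(\cP)$ in probability. Jensen's inequality gives
$$
\E_PF\ge n\Phi(\cP)+H(\sigma\mid G)-o(n)\ge n\bigl(\Phi(\cP)+\Sigma_k(\cP)\bigr)-o(n).
$$
The inequality $z\E_PF\le\KL(P\|Q)+\ln\E_Qe^{zF}$ and Statement \ref{conc}(i) imply
$$\E_PF-\E_QF\le L\sqrt{2M\,\KL(P\|Q)}.$$
Hence $\liminf\E_QF/n\ge\Phi(\cP)+\Sigma_k(\cP)-L\sqrt{2\bq\varepsilon}$. Taking the supremum and letting $\varepsilon\to0$ proves the theorem.

\subsection{Proof of Lemma \ref{repair}}\label{ss42}

\subsubsection{Choice of the process}

Put
$$\mu_n(G,\sigma)=Q(G)\exp\bigl(n\Phi(N_r(G,\sigma))-F(G)\bigr).$$
Take a subsequence along which $\E F/n$ tends to its upper limit, and the frequencies of the colors of all levels converge jointly in distribution under $\mu_n$. Let $\cP$ be a point in the support of the limit. Under $Q$ few vertices are close to short cycles. By a diagonal argument, there is a further subsequence with sets $E_n$ such that $\mu_n(E_n)\ge1/n$ and every sequence of pairs $(G,\sigma)\in E_n$ converges locally to $\cP$.

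Statement \ref{count} gives $1/n\le e^{n\Sigma_k(\cP)+o(n)}$, so $\Sigma_k(\cP)\ge0$. For $\varepsilon>0$, the event $F<\E F-\varepsilon n$ has exponentially small probability. Therefore
$$
\frac1{2n}\le\exp\bigl(n\Phi(\cP)+n\Sigma_k(\cP)-\E F+\varepsilon n+o(n)\bigr),
$$
which proves the first claim of the lemma. Also
$$\varepsilon_k:=\Sigma_k(\cP)-\lim_{i\to\infty}\Sigma_i(\cP)\to0 .$$
Fix $k$, $R$ and $\delta$. Let $\tau$ be the level $k$ coloring of a pair $(G,\sigma)\in E_n$. We shall change a few edges of $G$ so that $\tau$ looks like the Markov tree of $\cP_k$. The bounds on the number of changes will not depend on $R$ or $\delta$.

\subsubsection{Layers}

Give each edge an independent uniform {\it layer} $j\in\{1,\dots,J\}$, where $J$ is large. Ports inherit the layers of their edges. The {\it class} of an edge or port is the pair $(c,j)$, and its mass is $q_{cj}=q(c)/J$. For a port $x$ of layer $j$, let $\cT_x$ be the component of its vertex in the graph formed by the layers below $j$. We root it at $x$ and record the colors and the layers of all its ports. Let $I_{cj}=I(\cT_x;\cT_y)$ for a random edge $xy$ of class $(c,j)$ in the tree $\cP$. We claim that
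\begin{equation}\label{info}
\sum_{c,j}q_{cj}I_{cj}\le\varepsilon_k .
\end{equation}

It suffices to prove this for the trees truncated at a depth $D$. Put $k'=k+D+1$. Choose integer counts that approximate $\cP_{k'}$, and consider the planted model of $\cP_k$ with the induced counts. By Statement \ref{count}, its level $k'$ counts are the chosen ones with probability $\exp(-n(\Sigma_k-\Sigma_{k'})+o(n))$. Conditionally on this, it is the planted model of $\cP_{k'}$. So with high conditional probability the empirical laws of the truncated pairs $(\cT_x,\cT_y)$ are close to those in $\cP$.

On the other hand, given $\tau$ and the layers of the ports, the classes are matched independently and uniformly. Expose the layers in increasing order. In a uniform matching with $s$ edges, two given functions of the ends, with bounded ranges, have empirical mutual information at least $I$ with probability at most $e^{-sI+O(\ln s)}$. So the same event has probability at most $\exp(-n\sum q_{cj}I_{cj}+o(n))$. Comparing the two estimates gives \eqref{info}.

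\subsubsection{Repair of the layers}

We treat the layers $j=1,\dots,J$ in turn. For a port $x$ of layer $j$, let $a_x$ be its tree of depth $2R$ in the already repaired layers below $j$, again with colors and layers of all ports. In class $(c,j)$, let $\pi$ be the limiting law of $(a_x,a_y)$ over the edges $xy$. Let $\pi^\times$ be the product of its marginals, and let $\theta_{cj}$ be the distance between $\pi$ and $\pi^\times$.

Cut each edge of the class independently with probability $(1-\pi^\times/\pi)_+(a_x,a_y)$. Leave untouched the edges whose color or pair of values has limiting frequency zero. The measures $(\pi-\pi^\times)_+$ and $(\pi^\times-\pi)_+$ have the same marginals. So we can choose an admissible table of numbers of pairs equal to $nq_{cj}(\pi^\times-\pi)_++o(n)$. Rematch the freed ports of the class uniformly at random subject to this table. The limiting law of $(a_x,a_y)$ is now $\pi^\times$. Let $G'$ be the final graph. It respects $\tau$, so $\tau$ is also the level $k$ coloring of $(G',\sigma)$.

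The limits used here exist by induction. Consider $G$ together with all new edges and the cutting decisions. Independent decisions and local functions preserve local convergence in probability. A new edge leads to a uniformly random freed port with a prescribed class and value of $a$. In the limit it therefore attaches an independent copy of the current tree, conditioned on these data. In particular, all limits are trees.

By the same induction, for an original edge $xy$ the value $a_x$ is obtained from $\cT_x$ by the cutting decisions inside $\cT_x$ and by attaching independent copies. The value $a_y$ is obtained from $\cT_y$ with independent randomness. So the mutual information of $\pi$ is at most $I_{cj}$. Pinsker's inequality, the Cauchy--Schwarz inequality and \eqref{info} give
\begin{equation}\label{theta}
\bar\theta:=\sum_{c,j}q_{cj}\theta_{cj}\le\sqrt{\bq\,\varepsilon_k/2}.
\end{equation}

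Now consider a finite tree $\Gamma$ of diameter at most $2R$, with colors and with layers on all ports, whose edges lie in distinct layers. Let $D(\Gamma)$ be the limiting number of its copies per vertex in $G'$. Its highest edge, of class $(c,j)$, splits it into $\Gamma_1$ and $\Gamma_2$. Their presence at the ends $x,y$ of an edge is determined by $a_x$ and $a_y$, which are independent. Hence
$$D(\Gamma)=D(\Gamma_1)D(\Gamma_2)/q_{cj}.$$
The Markov tree with independent layers satisfies the same recursion and has the same values on single vertices. In that tree, an $R$-ball has two edges in one layer with probability $O(1/J)$. So for large $J$, with probability tending to $1$, the $R$-balls of $(G',\tau)$ are distributed within $\delta$ of those of the Markov tree.

\subsubsection{The distribution of the repaired graph}

Let $s_{cj}$ be the number of edges cut in class $(c,j)$. Call the procedure successful if the conclusion of the last paragraph holds and all the counts above are within a suitable $o(n)$ of their limiting values. If $(G,\sigma)$ has law $\mu_n$, then it belongs to $E_n$ and the procedure is successful with probability at least $1/(2n)$.

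We have $(\pi^\times-\pi)_+\le\pi^\times$. So the mutual information of the distribution $(\pi^\times-\pi)_+/\theta_{cj}$ is at most $\ln(1/\theta_{cj})$. By Stirling's formula, a particular successful rematching of the class has probability at most
$$
\frac1{s_{cj}!}\exp\bigl(nq_{cj}\theta_{cj}\ln(1/\theta_{cj})+o(n)\bigr).
$$
By concavity, $\sum q_{cj}\theta_{cj}\ln(1/\theta_{cj})\le\bar\theta\ln(\bq/\bar\theta)$.

Fix a result $G'$, a marking $\sigma$, the layers of the edges of $G'$, and the set of rematched edges. These data determine $\tau$. So at most $\prod s_{cj}!$ graphs $G$ are compatible with them. Each differs from $G'$ by at most $\bar\theta n+o(n)$ switchings, and hence
$$\mu_n(G,\sigma)\le e^{2L\bar\theta n+o(n)}\mu_n(G',\sigma).$$
There are at most $\exp(n\bq h(\bar\theta/\bq)+o(n))$ sets of rematched edges. The number of assignments of layers cancels the probability of each assignment. Summing over all these data and over $\sigma$, we find that the probability of a success with result $G'$ is at most $e^{\kappa n+o(n)}Q(G')$, where
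$$
\kappa=\bar\theta\ln(\bq/\bar\theta)+\bq\,h(\bar\theta/\bq)+2L\bar\theta .
$$
Thus the successful results have total $Q$-probability at least $e^{-\kappa n-o(n)}$. By \eqref{theta}, $\kappa\to0$ as $k\to\infty$, uniformly in $R$, $\delta$ and $J$. This proves Lemma \ref{repair}.

\subsection{Proof of Lemma \ref{cert}}\label{ss43}

Let $W=T(W_\theta)$ and put $U_0=W_\theta$. We have to show that $\cB(U_0)\le\Sigma(p)+\kappa$.

Fix $\eta\in(0,1)$. We reveal the color of each vertex $v$ independently with probability $\eta$, and write $X_v=1$ if it is revealed. Let $T_\eta$ and $\cB_\eta$ be $T$ and $\cB$ with this additional observation at the vertex. Put $U_{i+1}=T_\eta U_i$. Since $U_1\succeq W\succeq U_0$, the channels $U_i$ increase. Their posterior laws increase in the convex order, so they converge to a channel $V=T_\eta V$.

\subsubsection{Monotonicity of the Bethe entropy}

Let $U\preceq U'=T_\eta U$. Realize each $U$-observation $Y$ by simulation from a $U'$-observation $Y'$. At a vertex, replace $Y_1,\dots,Y_d$ by $Y'_1,\dots,Y_d'$ one at a time. Given the color of port $i$ and $Y_i$, the variable $Y_i'$ is independent of everything else. So the information gained at step $i$ can only increase if we forget the earlier replacements. The remaining data at the vertex then form a $U'$-observation of port $i$ from its own side. Summing over the ports, we see that the vertex term of $\cB_\eta$ decreases by at most
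$$
\bq\,\bigl(I(c;Y'^+\mid\ell,Y^+,Y'^-)+I(c;Y'^-\mid\ell,Y^-,Y'^+)\bigr).
$$
The edge entropy $\bq H(c\mid\ell,Y^+,Y^-)$ decreases by
$$
\bq\,\bigl(I(c;Y'^+\mid\ell,Y^+,Y^-)+I(c;Y'^-\mid\ell,Y^-,Y'^+)\bigr),
$$
which is at least as large, for the same reason. Hence $\cB_\eta(U')\ge\cB_\eta(U)$, and
\begin{equation}\label{mono}
\cB_\eta(V)\ge\cB_\eta(U_0)=\cB(U_0)-o_\eta(1).
\end{equation}

\subsubsection{The messages are local}

We define a message $\nu_x$ at every port $x$ of the Markov tree. Given $(\tau,X)$ in a ball, let the observations entering the ball be independent with channel $V$. Let $\nu_x$ be the posterior law of the color of $x$ given all observations on its own side of the edge. These observations are the types, the ports, the revealed colors and the entering observations. Since $V=T_\eta V$, the definitions for different balls are consistent. They give a process on the whole tree that is invariant under a change of root.

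We show that $\nu_x$ is almost surely a function of the tree $(\tau,X)$. Let $\cT$ be this tree behind $x$ up to depth $k$. Let $\xi$ be the family of messages entering $\cT$. They are independent given $\cT$, and $\nu=\nu_x$ is a function of $(\cT,\xi)$.

Select each edge independently with probability $\varepsilon\le\theta$. Let $\nu^\circ$ be the posterior when everything beyond the selected edges is erased. Let $\tilde\nu$ be the message when everything beyond these edges is resampled given their colors. Both $\nu$ and $\tilde\nu$ are posteriors given more data than $\nu^\circ$, so
$$
\E\|\nu-\nu^\circ\|_2^2=\E\|\tilde\nu-\nu^\circ\|_2^2=\E\|\nu\|_2^2-\E\|\nu^\circ\|_2^2 .
$$
The channel of $\nu^\circ$ is $\tilde T^kV$, where $\tilde TU=T_\eta(U_\varepsilon)$. We have $(U_1)_\varepsilon\succeq W_\varepsilon\succeq U_0$, so $\tilde TU_1\succeq U_1$. For $k\ge k_0$ it follows that
$$V\succeq\tilde T^kV\succeq\tilde T^{k_0}U_1.$$
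The last channel tends to $U_{k_0+1}$ as $\varepsilon\to0$. Choosing first $k_0$ and then $\varepsilon$, we make $\E\|\nu-\tilde\nu\|_2^2$ as small as we wish, uniformly in $k\ge k_0$.

Given $\cT$, expand $\tilde\nu$ in the Hoeffding decomposition with respect to the independent coordinates of $\xi$. The term indexed by a nonempty set of coordinates vanishes unless all of them survive the resampling. This has probability at most $(1-\varepsilon)^k$. By the Cauchy--Schwarz inequality and orthogonality,
$$
\E\bigl\|\E(\tilde\nu\mid\cT,\xi)-\E(\tilde\nu\mid\cT)\bigr\|_2^2\le(1-\varepsilon)^k .
$$
Also $\E(\tilde\nu\mid\cT,\xi)$ is close to $\nu$ in $L^2$. So $\nu$ is an $L^2$-limit of functions of finite parts of the tree, as claimed.

\subsubsection{Rounding the messages}

Put $W'=TV$. We view it as a law on posteriors, and write $W'_c$ for this law given the color $c$. The density of $W'_c$ with respect to $W'$ is proportional to $\nu(c)$.

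Choose $\delta\le\eta$ so small that the posteriors with a coordinate in $(0,\delta)$ have $W'_c$-measure at most $\eta\theta$ for every $c$. They form one exceptional cell. Divide the other posteriors into finitely many cells, in each of which every coordinate is zero or varies by a factor of at most $1+\delta$. For a port $x$ of $v$, let $Y_x$ be the color of $x$ if $X_v=1$, and the cell of $\nu_x$ otherwise.

We claim that the channel of $Y_x$ lies between $U_0$ and $V$. The upper bound is clear. Since $W'\succeq W$, for the lower bound it suffices to simulate $W'_\theta$. On the exceptional cell, output an erasure. On any other cell, output an erasure with probability $\theta$, and otherwise a sample from $W'$ conditioned on the cell. We have $(1-\eta)(1+\delta)\le1$ and $(1-\eta)(\theta+\eta\theta)\le\theta$. So for every $c$ the output on the event $X_v=0$ is, as a measure, at most the law of $W'_\theta$ given $c$. On the event $X_v=1$ the color is known, and we output the missing part of this law.

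\subsubsection{The first moment}

Let the mark $Z_v$ consist of $X_v$, the color $\tau_v$ if it is revealed, and the values $Y_x$ at the ports of $v$. It takes finitely many values. Up to an arbitrarily small probability of error, it is a function of $(\tau,X)$ in a ball of bounded radius.

Take a graph with a marking close to the Markov tree, add independent variables $X_v$, and apply this function. We obtain a marking whose frequencies at any prescribed level $R$ are close to those of $Z$. The cost of $p$ is less than $\kappa$, so Statement \ref{count} gives
\begin{equation}\label{first}
\Sigma_R(Z)\ge-\kappa\qquad\text{for every }R.
\end{equation}

For $i\le R$, let $p_{i,R}$ be the scheme whose colors are pairs of a level $i$ color of $\tau$ and a level $R$ color of $Z$. A coloring of this kind is determined by $(\tau,X,Y)$. The scheme of $(\tau,X)$ has entropy $\Sigma(p)+h(\eta)$. The values $Y$ are given by a fixed function of the $i$-ball of $(\tau,X)$ at all but a fraction $o_i(1)$ of the vertices. Comparing the numbers of colorings by Statement \ref{count}, we get, uniformly in $R$,
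\begin{equation}\label{upper}
\Sigma(p_{i,R})\le\Sigma(p)+h(\eta)+o_i(1).
\end{equation}

Let $B_v(i)$ be the $i$-ball around $v$, and put $B_e(i)=B_u(i)\cap B_v(i)$ for $e=uv$. By the chain rule,
\begin{equation}\label{chain}
\Sigma(p_{i,R})-\Sigma_R(Z)=H\bigl(\tau_{B_v(i)}\mid Z_{B_v(R)}\bigr)-\bq\,H\bigl(\tau_{B_e(i)}\mid Z_{B_e(R)}\bigr),
\end{equation}
where the conditioning includes types and ports.

Let $\cH$ be generated by the types, the ports, the variables $X$, the revealed colors and all messages $\nu$. Given $\cH$, the law of $\tau$ on a finite subtree is the posterior computed from the messages that enter the subtree. Indeed, this is so given the data in any larger ball together with the messages entering that ball, and these $\sigma$-algebras increase to $\cH$.

Conditioning on $Z$ in a large ball gives no more information than $\cH$. It gives at least the observations in a slightly smaller ball together with the values $Y$ entering it. These send to a fixed subtree independent observations whose channels lie between $U_{R-O(1)}$ and $V$. As $R\to\infty$, the right side of \eqref{chain} therefore tends to
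$$
H(\tau_{B_v(i)}\mid\cH)-\bq\,H(\tau_{B_e(i)}\mid\cH).
$$

Given $\cH$, the colors form a Markov chain on the tree. So their entropy on a subtree is the sum of the vertex entropies minus the sum of the edge entropies. For a fixed vertex or edge, the vertices $v$ and edges $e$ whose balls contain it form a finite tree, which has one more vertex than edges. By invariance under a change of root, the last expression equals
$$H(\tau_v\mid\cH)-\bq H(c_e\mid\cH)=\cB_\eta(V).$$
Combining this with \eqref{first} and \eqref{upper} and letting $i\to\infty$, we obtain $\cB_\eta(V)\le\Sigma(p)+h(\eta)+\kappa$. Now use \eqref{mono} and let $\eta\to0$. This proves Lemma \ref{cert}.

\subsection{Proof of Lemma \ref{planted}}\label{ss44}

Fix $\theta\in(0,1)$. Erase each edge independently with probability $\theta$, and call its ports {\it free}. Reveal the colors of $k$ independent uniform vertices. Let $\cD=\cD_k$ be the resulting data, and let $\nu_v$ and $\nu_x$ be the posterior laws of the colors of a vertex and of a port.

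For independent uniform vertices $u,u'$, the sum over $k$ of $I(\tau_u;\tau_{u'}\mid\cD_k,u,u')$ telescopes and is bounded. The same is true if $u'$ is replaced by a fixed number of vertices. Let $\Delta$ be the maximal degree. We can thus choose $k=k(n)\le\sqrt n$ so that the following holds.
\begin{quote}
$(*)$ For $\Delta+2$ independent uniform vertices, the expected distance between their joint posterior law and the product of its marginals is $o(1)$.
\end{quote}
Clearly $H(\tau\mid G)\le H(\tau\mid\cD)+o(n)$.

\subsubsection{A bound by local entropies}

We prove that
\begin{equation}\label{bethe}
H(\tau\mid\cD)\le\E\Bigl(\sum_vH(\nu_v)-\sum_{e\text{ not erased}}H(\nu_e)\Bigr)+o(n),
\end{equation}
where $\nu_e$ is the posterior at either port of $e$.

Round each coordinate of each $\nu_v$ up to a positive multiple of $\delta$, and call the result $\hat\nu_v$. Let $\hat\nu_x\ge\nu_x$ be the corresponding marginal sums at the ports. Let $\omega$ consist of all $\hat\nu_v$, the set of free ports and the revealed colors. Then
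$$
H(\tau\mid\cD)=H(\tau\mid\omega)-I(\tau;\cD\mid\omega),\qquad H(\tau\mid\omega)\le\E\sum_vH(\nu_v)+o_\delta(1)n .
$$

List the positive ports that are not free as $x_1,x_2,\dots$, and let $y_j$ be the partner of $x_j$. Put $\cF_j=(\omega,y_1,\dots,y_{j-1})$. Then $I(\tau;\cD\mid\omega)=\sum_jI(\tau;y_j\mid\cF_j)$. Write $c_x$ for the color of a port $x$, and use the test function
$$\psi=\mathbf 1\{c_{x_j}=c_{y_j}\}/\hat\nu_{x_j}(c_{x_j})$$
in the variational formula for relative entropy. It gives
$$
I(\tau;y_j\mid\cF_j)\ge\E\ln\psi+1-\E'\psi,
$$
where under $\E'$ the variables $\tau$ and $y_j$ are made independent given $\cF_j$. We have $\E\ln\psi\ge\E H(\nu_{x_j})-o_\delta(1)$.

Let $D_{xy}$ be the $\ell^1$ distance between the joint posterior of $(c_x,c_y)$ and $\nu_x\otimes\nu_y$. Since $\sum_c\nu_x(c)\nu_y(c)/\hat\nu_x(c)\le1$, we get
$$
\E'\psi\le1+\delta^{-1}\,\E\sum_y\Prob(y_j=y\mid\cF_j)\,\E(D_{x_jy}\mid\cF_j).
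$$
It remains to show that, for fixed $\delta$, the last terms add up to $o(n)$.

Let $K_j$ be the relative entropy of $\Prob(y_j=\cdot\mid\cF_j)$ with respect to the uniform law on the available ports with the right label. Given $\tau$ and the free ports, the remaining matching is uniform on a fraction $e^{-O(n)}$ of all matchings. The rounded posteriors have entropy $O(n)$. Hence $\sum_j\E K_j=O(n)$. The set on which the law of $y_j$ has density greater than $A$ has probability at most $(K_j+1)/\ln A$. In all but $O(\varepsilon n)$ steps at least $\varepsilon n$ ports are available. So the sum in question is at most a constant times
$$
\frac A{\varepsilon n}\sum_{x,y}\E D_{xy}+\varepsilon n+\frac n{\ln A}.
$$
The first term is $o(n)$ by $(*)$. Letting $A\to\infty$, $\varepsilon\to0$ and then $\delta\to0$ proves \eqref{bethe}.

\subsubsection{The cavity equation}

For each sign and label, let $W(\cD)$ be the empirical law of the posteriors $\nu_y$ of the free ports with this sign and label. The color counts of the free ports are concentrated. So the mean of this law tends in probability to the law of $c$ given $\ell$. Pass to a subsequence along which $H(\tau\mid G)/n$ tends to its upper limit and $W(\cD)$ converges in distribution. The limit is a random channel $W$.

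Choose a type $t$ according to $\rho$, and a uniformly random vertex $v$ of this type all of whose ports are free. Reveal the partner $y_i$ of each port $i$ of $v$ independently with probability $1-\theta$, and call the new data $\cD^+$. The number of candidates for $v$ is linear and concentrated, and loops are rare. So $(\tau,\cD^+,v)$ is within $o(1)$ in total variation of $(\tau,\cD,v')$, where $v'$ is a uniform vertex.

The color counts among the candidates are concentrated too, and the unrevealed candidates are exchangeable given $\cD$. Hence $\nu_v$ tends in probability to $p(\cdot\mid t)$. Given $\tau$ and $\cD$, the erased edges form a uniform matching that respects the colors. Thus, up to $o(1)$ in total variation, the law of the partners has density
$$
\prod_i\mathbf 1\{c_{y_i}=c_i(\tau_v)\}\,\frac{q(\ell_i)}{q(c_i(\tau_v))}
$$
with respect to independent uniform free ports with the appropriate signs and labels. Here $\ell_i$ and $c_i(\tau_v)$ are the label and the color of port $i$.

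This density is bounded, so $(*)$ and Bayes' formula apply. Up to errors that tend to zero in probability, they give the following.

(a) Given $\cD$, the posterior of $\tau_v$ under $\cD^+$ is distributed as the posterior of a vertex color given its type and independent observations with channel $W(\cD)_\theta$.

(b) The posterior of a further uniform vertex is unchanged. Therefore $W(\cD^+)$ and $W(\cD)$ have the same limit.

Now take a port of $v$ with a given sign and label that remains free. By (a), given $\cD$ its new posterior has law $T(W(\cD)_\theta)$. On the other hand, it is a uniformly random free port of $\cD^+$ with this sign and label. So given $\cD^+$ its posterior has law $W(\cD^+)$. By (b), for all continuous functions $\phi$ and $\psi$,
$$
\E\Bigl(\phi(W)\int\psi\,dW\Bigr)=\E\Bigl(\phi(W)\int\psi\,dT(W_\theta)\Bigr).
$$
Hence $W=T(W_\theta)$ almost surely.

By (a), the vertex sum in \eqref{bethe}, divided by $n$, tends in expectation to the expected vertex term of $\cB(W_\theta)$. The posterior at a port of $v$ whose partner is revealed combines an observation with channel $T(W_\theta)=W$ from $v$ and an observation with channel $W$ from the partner. So the edge sum, divided by $n$, tends in expectation to $1-\theta$ times the expected edge entropy in $\cB(W)$. This differs from the expected edge entropy in $\cB(W_\theta)$ by $O(\theta)$. Therefore
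$$
\limsup\frac{H(\tau\mid G)}n\le\E\,\cB(W_\theta)+O(\theta)\le b(p)+O(\theta).
$$
Letting $\theta\to0$ proves Lemma \ref{planted}.

\end{document}
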